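\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools,esint,enumitem}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathsf g}
\newcommand{\f}{\mathsf f}
\newcommand{\w}{\mathsf w}
\newcommand{\sP}{\mathsf P}
\newcommand{\sH}{\mathsf H}
\newcommand{\sK}{\mathsf K}
\newcommand{\z}{\mathfrak z}
\newcommand{\D}{\,\mathrm d}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
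\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}}

\title[Uniform LSI for periodic Riesz gases]{Uniform Logarithmic Sobolev Inequalities for Periodic Riesz Gases in the Full Range $0<s<d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ particles on the torus $\T^d$, $d\ge2$, repelling through the Riesz kernel $|x|^{-s}$ with mean-field scaling. For every $0<s<d$, every temperature, and every external potential in $W^{2,\infty}$, we prove a logarithmic Sobolev inequality for all labeled observables with a constant independent of $N$. Previous results in dimension $d\ge2$ required both $s\le d-2$ and $s<d/2$. The theorem gives, on the torus, the uniform modulated logarithmic Sobolev inequality that Rosenzweig and Serfaty proposed as a route to generation of chaos. For $s>d-2$, a particle can be trapped by the others, and the one-site conditional laws satisfy no uniform Poincar\'e inequality. We show instead that the Fisher information of the particles forming a trap pays for the entropy of those inside it. The main tool is a multiscale non-concentration estimate for the energy, obtained by testing the balance of forces against convex functions from optimal transport.
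\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model and main theorem}

Fix $d\ge2$ and $0<s<d$. Let $\g$ be the Riesz kernel of $\T^d=\R^d/\mathbb Z^d$. Its nonzero Fourier coefficients are a positive multiple of $|\xi|^{s-d}$, normalized so that $\g(x)-|x|^{-s}$ is smooth on $[-\frac12,\frac12]^d$, and its additive constant is chosen so that $\g\ge0$. For $X=(x_1,\dots,x_N)\in(\T^d)^N$, the canonical ensemble and its Dirichlet energy are
\begin{equation}\label{eq:law}
 \D\PP^V_{N,\beta}\propto\exp\Big(-\beta\sum_iV(x_i)-\frac\beta N\sum_{i<j}\g(x_i-x_j)\Big)\D X,
 \qquad \cE(f):=\int|\nabla f|^2\D\PP^V_{N,\beta}.
\end{equation}
We usually write $\PP$ for $\PP^V_{N,\beta}$. For a finite measure $\nu$, set $\Ent_\nu(F):=\int F\log(F/\fint F\D\nu)\D\nu$. Relative entropy is denoted by $\sH(\cdot\mid\cdot)$.

\begin{theorem}[Uniform logarithmic Sobolev inequality]\label{thm:main}
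Let $d\ge2$, $0<s<d$, $I\Subset(0,\infty)$, and $\mathsf M<\infty$. There is $\rho_*=\rho_*(d,s,I,\mathsf M)>0$ such that
\begin{equation}\label{eq:lsi}
 \Ent_{\PP^V_{N,\beta}}(f^2)\le\frac2{\rho_*}\,\cE(f)
\end{equation}
whenever $N\ge2$, $\beta\in I$, $\|V\|_{W^{2,\infty}}\le\mathsf M$, and $f$ is Lipschitz on $(\T^d)^N$.
\end{theorem}

No symmetry of $f$ is assumed, and \eqref{eq:lsi} extends to the closed form domain by lower semicontinuity. Since $V$ is arbitrary, the theorem applies to the modulated Gibbs measure $\mathbb Q_{N,\beta}(\mu)$ of \cite{RS}. This is \eqref{eq:law} with $V=-\beta^{-1}\log\mu-\g*\mu$, where $\mu$ is a probability density.

\begin{corollary}[Modulated inequality and generation of chaos]\label{cor:chaos}
Let $d\ge2$, $0<s<d$, and $\beta>0$.
\begin{enumerate}[label=(\roman*)]
\item The measures $\mathbb Q_{N,\beta}(\mu)$ satisfy a logarithmic Sobolev inequality whose constant depends only on $d,s,\beta$ and an upper bound for $\|\log\mu\|_{W^{2,\infty}}$.
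\item Let $V=0$, and let $f_N^t$ be the law at time $t$ of the Langevin dynamics, that is, of the diffusion with Dirichlet form $\beta^{-1}\cE$. For every initial law,
\[
 \tfrac1N\sH(f_N^t\mid\mathrm dX)\le e^{-2\rho_*t/\beta}\,\tfrac1N\sH(f_N^0\mid\PP)+CN^{\frac sd-1}.
\]
\end{enumerate}
\end{corollary}

For $s\ge d-2$ and $V=0$, consider the mean-field flow $\mu^t$ started from a positive density in $W^{2,\infty}$. By \cite[Thms.~1.1 and~1.2]{CRS}, $\log\mu^t$ stays bounded in $W^{2,\infty}$ and tends to zero exponentially. Part (i) therefore holds along the whole flow, which is the periodic form of the hypothesis in the criterion of \cite{RS}. In (ii), one may replace $\mathrm dX$ by $(\mu^t)^{\otimes N}$ at the cost of a term $Ce^{-ct}$.

\subsection{The conditional entropy theorem}

Given a label $i$, let $\eta=(x_j)_{j\ne i}$ be the \emph{environment} of $x_i$, and let $\nu=\nu_\eta$ be the conditional law of $x_i$ under $\PP$. For a quantity $F$ depending on $i$ and $\eta$, write $\langle F\rangle:=\sum_i\int F\D\PP$.

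When $s>d-2$, the kernel $|x|^{-s}$ is strictly subharmonic away from the origin. An environment spread over a sphere of small radius $r$ then creates a well of depth $cr^{-s}$ at its center. Thus the Poincar\'e constant of $\nu_\eta$ is unbounded in $\eta$, however small $\beta$ is. The second inequality below says that the one-site estimate is nevertheless true after summation.

\begin{theorem}[Conditional entropies]\label{thm:cond}
In the setting of Theorem~\ref{thm:main}, there are $C$ and $N_0$, depending only on $(d,s,I,\mathsf M)$, such that for $N\ge N_0$ and Lipschitz $f$,
\begin{align}
 \Ent_\PP(f^2)&\le C\big\langle\Ent_\nu(f^2)\big\rangle,\label{eq:AT}\\
 \big\langle\Ent_\nu(f^2)\big\rangle&\le C\,\cE(f)+\frac1N\int f^2\D\PP.\label{eq:onesite}
\end{align}
\end{theorem}

\subsection{Proof strategy for the main theorem}

Inequality \eqref{eq:AT} follows from a pointwise bound on pair correlations that holds under every conditioning. We never compare $\PP$ with a product measure, and so the Hilbert--Schmidt threshold $s=d/2$ plays no role.

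For \eqref{eq:onesite}, we attach to each configuration a \emph{defect measure} $\z$ on $\T^d$. It records where forces fail to balance and where single particles are unstable. Its expected mass under $f^2\PP$ is at most $C\cE(f)$, up to a negligible error. Small clusters are harmless, because they can be cut open along a hyperplane to let a particle out. The real obstacles are dense walls, which may enclose a positive fraction of the particles. We must show that a wall carries a large defect, whatever its internal structure.

This is a deterministic statement. Repulsive forces do nonnegative work against the gradient of a convex function. Optimal transport provides a $1$-Lipschitz convex function on $\R^D$ with a kink of size $q^{-1/D}$ at each of $q$ given points. Taking $D=\lfloor s\rfloor+1$, we find that a balanced configuration cannot concentrate its energy on a set of dimension less than $D$. Potential barriers live on sets of dimension at most $s$, so they carry little energy. At small scales the remaining gas is nearly ideal, and force balance then rules out density peaks. At macroscopic scales the same conclusion follows from a regularity argument for limits of balanced configurations.

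\subsection{Relation to previous work and scope}

Our starting point is the paper of Rosenzweig \cite{Ros}, which proves a uniform logarithmic Sobolev inequality for the quadratically confined planar Coulomb gas at every $\beta$. Its \S7.4 announces joint work with Delgadino and Gvalani on the torus, at all temperatures. That work gives the logarithmic Sobolev inequality when $s\le d-2$ and $s<d/2$, and the Poincar\'e inequality when $s\le d-2$. At small coupling, Guillin, Liu, Nectoux, and Wu \cite{GLNW} proved the logarithmic Sobolev inequality on $\T^3$ for $0<s\le1$ and for the Coulomb gas on $\T^2$. Becker and Menegaki \cite{BM} obtained a uniform spectral gap for confined Coulomb gases, also at small coupling.

All these arguments use a one-site inequality that is uniform in the environment, and this is false for $s>d-2$. The logarithmic Sobolev results also use a bound on the modulated partition function, which is false for $s\ge d/2$ \cite{DGR}. Convexity gives uniform inequalities in dimension one \cite{CL,RS}, and the general Riesz case is described as open in \cite{RS}. For regular positive-definite interactions, see \cite{CNZ,Wang}.

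Several ideas below are borrowed. Lemma~\ref{lem:var} is Oppenheim's trickle-down argument \cite{Opp}; positive definiteness is also used for a spectral gap in the work announced in \cite{Ros}. The passage from two sites to $N$ sites is the local-to-global principle of \cite{CLV,GM}. Testing a positive divergence-free stress against a solution of a Monge--Amp\`ere problem is Serre's method of compensated integrability \cite{Serre1,Serre2}, and the resulting estimate is a relative of the reverse H\"older inequality of Fabes and Stroock \cite{FS}. We also use Onsager's smearing of point charges and the usual scheme of partial regularity.

Theorem~\ref{thm:main} concerns the torus and $s>0$, so it does not contain the planar theorem of \cite{Ros}. It requires two derivatives of $V$, whereas the announced work allows bounded $V$ in its range of exponents. The constant $\rho_*$ is not explicit.

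\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes notation and treats bounded $N$. Section~\ref{sec:AT} proves \eqref{eq:AT}. The defect measure is built in Section~\ref{sec:defect}, and Sections~\ref{sec:energy} and~\ref{sec:rough} contain the deterministic estimates. Section~\ref{sec:onesite} proves \eqref{eq:onesite}, Section~\ref{sec:proof} concludes, and Section~\ref{sec:outlook} lists open questions.

\section{Notation and fixed particle number}\label{sec:prelim}

Constants $C,c>0$ depend only on $(d,s,I,\mathsf M)$ unless a subscript indicates otherwise. ``Large $N$'' refers to a threshold that may also depend on the parameters fixed in a statement, but never on the configuration. By mollification we may take $V$ smooth, and from now on we write $V$ for $\beta V$. Put
\[
 W:=\tfrac\beta N\g,\qquad H:=\sum_iV(x_i)+\sum_{i<j}W(x_i-x_j),\qquad
 \phi(r):=\tfrac\beta Nr^{-s},\qquad a:=(\beta/N)^{1/s},\qquad\sigma:=d-s.
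\]
Thus $\phi(a)=1$. On $[-\frac12,\frac12]^d$, for $j\le2$,
\begin{equation}\label{eq:W}
 |\nabla^jW(x)|\le C\phi(|x|)|x|^{-j},\qquad\big|\nabla^j\big(W-\phi(|\cdot|)\big)\big|\le C/N.
\end{equation}
Configurations are collision-free. Let $x_{ij}$ be a shortest representative of $x_i-x_j$, and put $\phi_{ij}:=\phi(|x_{ij}|)$ and $d_i:=\min_{j\ne i}|x_{ij}|$. Balls $B(y,r)$ are closed. The number of particles in a set $F$ is $n(F)$, and $n(y,r):=n(B(y,r))$. A dyadic cube $B$ has center $y_B$ and concentric dilates $jB$, and its side is $b$ unless stated otherwise.

The density $e^{-H}$ vanishes to infinite order at collisions, which justifies every integration by parts below. We use Rothaus' lemma in the form \cite[Lemma~5.1.4]{BGL}
\begin{equation}\label{eq:rothaus}
 \Ent_\nu\big((u+c)^2\big)\le\Ent_\nu(u^2)+2\int u^2\D\nu\qquad(c\in\R).
\end{equation}

\begin{lemma}[Fixed particle number]\label{lem:fixed}
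Theorem~\ref{thm:main} holds with a constant depending also on $N$.
\end{lemma}

\begin{proof}
Constants here may depend on $N$. Let $\delta=\min_id_i$, say $\delta=d_1$. For any $K>2$ there is $r\in[\delta,K^N\delta]$ such that no particle has $r<|x_j-x_1|\le Kr$. Dilate the particles of $B(x_1,r)$ about $x_1$. By \eqref{eq:W}, $H$ decreases at rate at least $c\delta^{-s}-CK^{-s-1}r^{-s}-C$. Taking $K$ large gives $|\nabla H|\ge c\delta^{-s-1}$ for small $\delta$. Also $|\Delta H|\le C\delta^{-s-2}$. The ground-state inequality $\cE(f)\ge\int f^2(\frac14|\nabla H|^2-\frac12\Delta H)\D\PP$ then yields
\begin{equation}\label{eq:lyap}
 \int f^2\delta^{-2s-2}\D\PP\le C\cE(f)+C\int f^2\D\PP.
\end{equation}
Apply the logarithmic Sobolev inequality of the flat torus to $fe^{-H/2}$. Since $|H|+|\nabla H|^2\le C\delta^{-2s-2}$, we get $\Ent_\PP(f^2)\le C\cE(f)+C\int f^2\D\PP$.

The collision-free set is connected because $d\ge2$. Hence $\{\delta\ge\delta_0\}$ lies in a smooth connected domain compactly contained in that set. Let $c$ be the mean of $f$ on this domain. The Poincar\'e inequality there, together with \eqref{eq:lyap} for $f-c$, gives $\Var_\PP(f)\le C\cE(f)$ if $\delta_0$ is small. Now use \eqref{eq:rothaus}.
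\end{proof}

In Sections~\ref{sec:AT}--\ref{sec:onesite}, $N$ is large.

\section{Approximate tensorization of entropy}\label{sec:AT}

Let $\f:=1-e^{-W}$. Then $0\le\f\le\min(1,W)$ and $\|\f\|_1\le C/N$. By dominated convergence,
\begin{equation}\label{eq:mayer}
 N\|W-\f\|_1+N\|\f\|_2^2\longrightarrow0.
\end{equation}
Call $(n,\w)$ \emph{admissible} if $\w=e^{-V}\prod_{l=1}^m(1-t_l\f(\cdot-y_l))$ with $t_l\in[0,1]$ and $n+m\le N$. Let $\PP_n^\w$ be the law of $(z_1,\dots,z_n)$ with density proportional to $\prod_j\w(z_j)\prod_{i<j}e^{-W(z_i-z_j)}$. This class contains $\PP$ and is closed under conditioning on coordinates.

The one-point density $\pi$ of $\PP_n^\w$ satisfies $\pi\asymp\w$. Indeed, given the other points, $z_1$ has density proportional to $\w e^{-\sum_{j>1}W(\cdot-z_j)}$, and the normalizing constant lies in $[c,C]$ by Jensen's inequality. This gives $\pi\le C\w\le C$. A second use of Jensen's inequality, now in $(z_j)_{j>1}$, gives $\pi\ge c\w$. In the same way, the two-point density is $(1+h)\,\pi\otimes\pi$ with $h$ bounded.

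\begin{lemma}[Linear statistics]\label{lem:var}
For admissible $(n,\w)$, one has $\Var(\sum_ju(z_j))\le2N\|u\|_\infty^2$.
\end{lemma}

\begin{proof}
Let $\lambda_n\ge0$ be the least constant such that $\Cov(u(z_1),u(z_2))\le\lambda_n\Var u(z_1)$ for all $u$ and all admissible $(n,\w)$. For $n=2$, we may assume $\int u\w=0$. Positive definiteness of $W$ gives
\[
 -\iint\f(x-y)(u\w)(x)(u\w)(y)\le\iint(W-\f)(x-y)(u\w)(x)(u\w)(y)\le C\|W-\f\|_1\int u^2\w.
\]
Hence $\lambda_2\le1/(2N)$ by \eqref{eq:mayer}.

For $n+1$ points, the operator $u\mapsto\mathbb E[u(z_2)\mid z_1]$ is compact and self-adjoint on mean-zero functions. Its kernel is positive almost everywhere, so its eigenvalues are less than one. Let $u$ be a normalized eigenfunction with eigenvalue $\lambda>0$. Applying the definition of $\lambda_n$ conditionally on $z_3$ and averaging gives $\lambda-\lambda^2\le\lambda_n(1-\lambda^2)$. Thus $\lambda_{n+1}\le\lambda_n/(1-\lambda_n)$, and so $\lambda_n\le1/N$ for all $n\le N$.
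\end{proof}

\begin{lemma}[Pair correlations]\label{lem:pair}
There is a constant $M$ such that $-2\f(x-y)-M/N\le h(x,y)\le M/N$ for all admissible $(n,\w)$ with $n\ge2$.
\end{lemma}

\begin{proof}
We argue by induction on $n$. Write $\f_x=\f(x-\cdot)$, and let $Z(t,t')$ be the expectation of $\prod_j(1-t\f_x(z_j))(1-t'\f_y(z_j))$ under $\PP^\w_{n-2}$. The two-point density of $\PP^\w_n$ is proportional to $\tilde\pi(x)\tilde\pi(y)G(x,y)$, where $\tilde\pi$ is the one-point density of $\PP_{n-1}^\w$, $G=(1-\f(x-y))e^\Gamma$, and
\[
 \Gamma=\log\frac{Z(1,1)}{Z(1,0)Z(0,1)}=\int_0^1\!\!\int_0^1\Cov\Big(\sum_ju(z_j),\sum_jv(z_j)\Big)\D t\D t'.
\]
Here $u=\f_x/(1-t\f_x)$, $v=\f_y/(1-t'\f_y)$, and the covariance is taken under $\PP^{\w'}_{n-2}$ with the admissible weight $\w'=\w(1-t\f_x)(1-t'\f_y)$. In terms of the one- and two-point functions $\pi',h'$ of that measure, the covariance equals
\[
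 (n-2)\Cov_{\pi'}(u,v)+(n-2)(n-3)\iint(u\pi')(z)\,h'(z,z')\,(v\pi')(z').
\]
Note that $u\pi'\le C\f_x$, $v\pi'\le C\f_y$, and $uv\pi'\le C\f_x\f_y$.

Split $u$ and $v$ into their parts inside and outside $B(x,r)$ and $B(y,r)$, respectively. The outer parts are bounded by $C_r/N$, so their covariance is at most $C_r/N$ in absolute value by Lemma~\ref{lem:var}. For the other terms we use the displayed formula, the induction hypothesis, and $N\int_{B(0,r)}\f\le Cr^\sigma$. This gives
\[
 |\Gamma|\le C\big(N\f*\f+N^2\f*\f*\f\big)(x-y)+(C_r+Cr^\sigma M)/N.
\]
The first term is at most $\frac14\f(x-y)+C/N$. For $|x-y|\le a$ this follows from $\f\ge c$ and \eqref{eq:mayer}. For $|x-y|>a$ it follows from $\f\ge cW$ and the fact that $\g*\g+\g*\g*\g=o(\g)$ at the origin.

Put $M'=C_r+Cr^\sigma M$, enlarging $C_r$. Then $1-\frac54\f-M'/N\le G\le e^{M'/N}$. Hence $\int G(x,y)\tilde\pi(y)\D y=1+O(M'/N)$ uniformly in $x$, and $1+h=G\,(1+O(M'/N))$. The claimed bounds therefore hold with $CM'$ in place of $M$. We choose $r$ small and then $M$ large, so that $CM'\le M$. For $n\le3$ the term with $h'$ is absent, which starts the induction.
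\end{proof}

\begin{proof}[Proof of \eqref{eq:AT}]
Let $\epsilon=M/N$. By Lemma~\ref{lem:pair}, the two-point law of $\PP_n^\w$ has the form $\pi_2=(1+\epsilon)\pi\otimes\pi-\epsilon\mathsf R$, where $\mathsf R$ is a coupling of $\pi$ with itself. Let $\mathsf Q_2$ be a law with marginals $u\pi$ and $v\pi$. Put $\psi(t)=t\log t-t+1$ and $S=\int(\psi(u)+\psi(v))\D\pi$, so that $S$ is the sum of the two marginal relative entropies. One has $-(t-1)(t'-1)\le C(\psi(t)+\psi(t'))$ for all $t,t'\ge0$. The Donsker--Varadhan inequality therefore gives
\[
 \sH(\mathsf Q_2\mid\pi_2)\ge S-\log\int u\otimes v\D\pi_2
 \ge S+\epsilon\int(u-1)\otimes(v-1)\D\mathsf R\ge(1-C/N)S.
\]
Now let $\mathsf Q=f^2\PP$ be a probability measure. Let $H_j$ be the average, over sets of $j$ labels, of the relative entropy between the corresponding marginals of $\mathsf Q$ and $\PP$, and let $\Delta_j=H_{j+1}-H_j\ge0$. Applying the last inequality conditionally on $j$ coordinates gives $\Delta_j+\Delta_{j+1}\ge2(1-C/N)\Delta_j$. Hence $\Delta_j\le C\Delta_{N-1}$ for all $j$, and $H_N\le CN\Delta_{N-1}$. This is \eqref{eq:AT}.
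\end{proof}

\section{A defect measure controlled by the Dirichlet energy}\label{sec:defect}

\subsection{Scales}

Define
\[
 D:=\lfloor s\rfloor+1,\qquad\kappa:=\frac{D-s}{4D},\qquad\tau:=\frac\kappa2,\qquad\gamma:=\frac\kappa4,\qquad\alpha:=s+\gamma.
\]
Then $D-1\le s<\alpha<s+\tau<D\le d$. Fix a large $p=p(d,s)$ and then a small $\varepsilon>0$. Set
\[
 k:=N^\varepsilon,\qquad T:=(\log N)^4,\qquad L:=k^{1/(2d+8)},
\]
and let $\ell_0,\ell$ be powers of two with $\ell_0\asymp ak^p$ and $N\ell^\alpha\asymp k^4$. Since $\alpha>s$, we can choose $\varepsilon$ so that
\begin{equation}\label{eq:scales}
 \ell_0/\ell\le k^{-p^2},\qquad\ell\le k^{-3}.
\end{equation}

The local energy $E$ and the local mass $m$ are defined by
\[
 w_i(r):=1+\sum_{j\ne i}\phi_{ij}\min\Big(1,\frac r{|x_{ij}|}\Big),\qquad
 m(y,r):=\sum_{x_i\in B(y,r)}w_i(r)=:n(y,r)+E(y,r).
\]
We measure the strength of the interaction at a given scale by
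\[
 \omega(y,r):=\frac\beta N\sum_j\frac{r^\tau}{(r+|x_j-y|)^{s+\tau}},\qquad
 \omega_B:=\frac\beta N\sum_{B'}\frac{n(B')\,b^\tau}{(b+\dist(B,B'))^{s+\tau}},
\]
where $B'$ runs over the dyadic cubes with the same side as $B$. For $y\in B$ and $R\ge r$,
\begin{equation}\label{eq:omega}
 \omega_B\asymp\omega(y,b),\qquad\omega(y,r)\asymp\sum_{t=r,2r,4r,\dots}(r/t)^\tau\phi(t)n(y,t),\qquad\omega(y,R)\le(R/r)^\tau\omega(y,r).
\end{equation}
The particles outside $3B$ exert a total force at most $C\omega_B/b$ at points of $B$.

\subsection{Opening small clusters}

Say that a dyadic cube $B$ is \emph{calm} for an environment $\eta$ if $n(7B)\le k^5$ and $\omega_B\le1$, both computed in $\eta$. Regard $f$ as a function of the tagged particle, and set $\cD_B:=\inf_c\int_{3B}(f-c)^2\D\nu$.

\begin{lemma}[Local Poincar\'e inequality]\label{lem:calm}
For $b\in\{\ell_0,\ell\}$, one has $\big\langle\sum_B\cD_B\big\rangle\le Cb^2\cE(f)$, where the sum is over calm cubes of side $b$.
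\end{lemma}

\begin{proof}
Put $q=k^5$, $t_0=aq^{1/s}$, and $t=aq^{2+2/s}$. Since $p$ is large, $q^4t\le b$. Let $B$ be calm, and let $U_0\ge0$ be the potential of the particles of $\eta$ in $7B$. On $5B$ the rest of the potential is $C/b$-Lipschitz, so the density of $\nu$ is comparable to a constant times $e^{-U_0}$. Call $x\in5B$ \emph{free} if $\dist(x,\eta)\ge t$. The other points fill a volume at most $Cqt^d$.

\step{Step 1: free points.} Let $x$ be free, and let $x''$ be uniform in $5B$. The segment $[x,x'']$ comes within $t_0$ of $\eta$ with probability at most $Cq(t_0/t)^{d-1}\le\frac14$. Otherwise $U_0\le C$ along it. Join two free points $x,x'$ through a common $x''$ and average. This gives
\[
 |f(x)-f(x')|\le C\big(J(x)+J(x')\big),\qquad J(x):=\int_{5B\cap\{U_0\le C\}}\frac{|\nabla f(y)|}{|x-y|^{d-1}}\D y.
\]
Let $c$ be the Lebesgue mean of $f$ over the free points. We bound $J$ in $L^{2d/(d-1)}(5B)$ by Young's inequality and then apply H\"older's inequality. For every set $F$ of free points,
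\begin{equation}\label{eq:free}
 \int_F(f-c)^2\D\nu\le C(|F|/b^d)^{1/d}\,b^2\int_{5B}|\nabla f|^2\D\nu.
\end{equation}

\step{Step 2: the other points.} Let $x\in3B$ be not free. Choose the least $r\in\{4t,8t,\dots,4(q+1)t\}$ such that no particle $y$ has $r\le|y-x|<r+4t$. The point $z(x)=x+(r+2t)e_2$ is free. The map $z$ is a translation for each value of $r$, and its image has volume at most $Cq^2t^d$. By \eqref{eq:free}, the integral of $(f(z(x))-c)^2$ over these $x$ is at most $Cq^2(t/b)\,b^2\int_{5B}|\nabla f|^2\D\nu$. It remains to compare $f(x,\eta)$ with $f(z(x),\eta)$.

We join these configurations by a path $(X^u)_{0\le u\le1}$ of speed at most $Cqt$, in three stages.
\begin{enumerate}
\item Each particle $y$ of $\eta$ with $|y-x|<r$ is translated by $t\,\mathrm{sign}((y-x)\cdot e_1)\,e_1$.
\item The tagged particle moves straight from $x$ to $z(x)$.
\item The translations of the first stage are undone.
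\end{enumerate}
At every time, each pair in $7B$ is either at least as far apart as it was initially, or at distance at least $t$. Moreover, $q^2\phi(t)\le1$, and the total displacement is at most $Cqt\le b$. Hence $H(X^u)\le H(X^0)+C$ by \eqref{eq:W}.

Fix $i$, $r$, and $u$. The map $X^0\mapsto X^u$ is piecewise a translation. It is also injective, because $X^u$ determines $x$, then the particles that were moved, and then their signs. So it preserves Lebesgue measure. In $X^u$, every moving particle is within $Cqt$ of particle $i$, and at most $q+1$ particles are within $b$ of particle $i$. For given $X^u$, a label can therefore be moving for at most $q+1$ choices of $i$. By Cauchy--Schwarz along the path and summation over $r$, $i$, and $B$, the total contribution of $(f(x,\eta)-f(z(x),\eta))^2$ is at most $Cq^4t^2\cE(f)\le Cb^2\cE(f)$.
\end{proof}

\subsection{Construction of the defect measure}

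For a vector field $Y$ on $\T^d$, let $\partial_Y:=\sum_iY(x_i)\cdot\nabla_i$, and define the \emph{virial}
\[
 \cV(Y):=\sum_i\dv Y(x_i)-\partial_YH=\sum_i(\dv Y-Y\cdot\nabla V)(x_i)-\sum_{i<j}\big(Y(x_i)-Y(x_j)\big)\cdot\nabla W(x_{ij}).
\]
Put $\rho_i:=\min(d_i,a)$, $\sK_i:=\sum_{j\ne i}\phi_{ij}|x_{ij}|^{-2}$, and $\Lambda_i:=\rho_i^2\sK_i$. Then
\begin{equation}\label{eq:Lambda}
 \phi(\rho_i)\le1+\Lambda_i\le w_i(\ell_0).
\end{equation}
Fix a small constant $c_0=c_0(d,s)$. Particle $i$ is \emph{unstable} if $\Lambda_i\ge T$ and, for some unit vector $e$,
\[
 \sum_{j\ne i}\phi_{ij}|x_{ij}|^{-4}(e\cdot x_{ij})^2\le c_0\sK_i.
\]
It is \emph{close} if $d_i\le ak^{p/2}$ and the dyadic cube $B\ni x_i$ of side $\ell_0$ has $n(7B)\le k$ and $\omega_B\le1$. Let $\cN(Q)$ be the number of close particles in $Q$.

\begin{proposition}[Defect measure]\label{prop:defect}
To each configuration one can attach a measure $\z$ on $\T^d$, with total mass $\|\z\|$, such that
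\begin{equation}\label{eq:defect}
 \int\|\z\|f^2\D\PP\le C\cE(f)+N^{-2}\int f^2\D\PP
\end{equation}
for all Lipschitz $f$, and such that the following hold for every configuration.
\begin{enumerate}[label=\textup{(D\arabic*)}]
\item\label{D1} Let $\ell_0\le b\le R\le\frac14$. If $Y$ is supported in $B(y,\frac34R)$ and $|\nabla^jY|\le Rb^{-j}$ for $0\le j\le d+3$, then
\[
 |\cV(Y)|\le C\big(m(y,R)+(R/b)^d\big)^{1/2}\Big((R/b)^{1+d/2}T+\log(2R/b)\,R^{3/4}\z(B(y,R))^{1/2}\Big).
\]
\item\label{D2} If particle $i$ is unstable, then $\z(\{x_i\})\ge\sK_i$.
\item\label{D3} If $Q$ is dyadic with side at least $\ell/(100d)$, then $\cN(Q)\le k^{-3}n(Q)+Ck+k^{-2}\ell^{3/2}\z(Q)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We construct one measure for each property and add them. Normalize $\int f^2\D\PP=1$.

\step{Step 1: force balance.} Let $B$ be dyadic with side $b'\in[\ell_0/(200d),\frac1{16}]$. Let $Y$ be supported in $3B$, with $|\nabla^jY|\le(b')^{1-j}$ for $j\le2$. Choose a smooth $\psi$ with $\mathbf 1_{3B}\le\psi\le\mathbf 1_{5B}$, and put $\hat m=1+\sum_i\psi(x_i)w_i(b')$. Since $Y\cdot\nabla\psi=0$, \eqref{eq:W} gives
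\[
 |\cV(Y)|+|\partial_Y\cV(Y)|+|\partial_Y\hat m|\le C\hat m.
\]
Let $\zeta=\cV(Y)/\sqrt{\hat m}$ and $\theta=\log(1+e^{\zeta-T})$. As $0\le\mathrm d\theta/\mathrm d\zeta\le\theta$, we have $|\partial_Y(\theta/\sqrt{\hat m})|\le C\theta$. Integration by parts yields
\[
 \int f^2\theta(\zeta-C)\D\PP\le-2\int f\frac\theta{\sqrt{\hat m}}\,\partial_Yf\D\PP\le2b'\Big(\cE_B\int f^2\theta^2\D\PP\Big)^{1/2},
\]
where $\cE_B:=\int\sum_{x_i\in3B}|\nabla_if|^2\D\PP$. Considering $\zeta\ge T/2$ and $\zeta<T/2$ separately, we see that $\theta(\zeta-C)\ge\frac12\theta^2-Ce^{-T/4}$. Therefore
\begin{equation}\label{eq:theta}
 \cV(Y)\le\sqrt{\hat m}\,(T+\theta),\qquad\int f^2\theta^2\D\PP\le C(b')^2\cE_B+Ce^{-T/4}.
\end{equation}

Now take any field supported in $2B$ that satisfies the derivative bounds up to order $d+3$. Expand it in a Fourier series on $3B$ and multiply by a fixed cutoff. It becomes a combination of fixed fields of the above type, indexed by frequencies $\xi$, with coefficients $O((1+|\xi|)^{-d-1})$. Let $\theta_B$ be the sum of the variables $\theta$ of these fields and of their negatives, weighted by $(1+|\xi|)^{-d-1}$. Then \eqref{eq:theta} holds, up to constants, with the single variable $\theta_B$ for all such fields.

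The first measure is the sum, over all these cubes, of $(b'\log(2/b'))^{-2}\theta_B^2\,\delta_{y_B}$. Its expected mass is at most $C\cE(f)+N^{-3}$, because $\sum_{b'}\log^{-2}(2/b')<\infty$. To obtain \ref{D1}, decompose $Y$ by a partition of unity at a dyadic scale $b'\in(\frac b{200d},\frac b{100d}]$. Then apply Cauchy--Schwarz and the bound $R\log(2/b')\le CR^{3/4}\log(2R/b)$.

\step{Step 2: unstable particles.} Fix $\eta$, write $\D\nu\propto e^{-U}\D x$, and let $x$ be an unstable position with parameters $\rho,\sK,\Lambda,e$. We have
\[
 \partial_e^2\phi(|v|)=s\phi(|v|)|v|^{-2}\big((s+2)(e\cdot v)^2|v|^{-2}-1\big).
\]
So if $c_0$ and $c'$ are small, then $\partial_e^2U\le-c\sK$ on $B(x,c'\rho)$. Here $V$, the remainder in \eqref{eq:W}, and the particles at distance at least $\frac14$ contribute $O(1)=o(\sK)$. The ground-state inequality gives $c\sK\int u^2\D\nu\le\int|\partial_eu|^2\D\nu$ for $u$ supported in this ball.

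Insert $J\asymp\sqrt\Lambda$ equally spaced concentric balls between $B(x,c'\rho/2)$ and $B(x,c'\rho)$, and apply the inequality to $f$ times a cutoff between consecutive ones. If $J/\sqrt\Lambda$ is a small constant, then $\sK\int f^2\D\nu$ over each ball is at most half of its value over the next one, plus $C\int_{B(x,c'\rho)}|\nabla f|^2\D\nu$. Thus
\[
 \sK\int_{B(x,c'\rho/2)}f^2\D\nu\le\int_{B(x,c'\rho)}\big(C|\nabla f|^2+\sK e^{-c\sqrt\Lambda}f^2\big)\D\nu.
\]
By \eqref{eq:Lambda}, $\sK\le a^{-2}\Lambda(1+\Lambda)^{2/s}$. Since $\Lambda\ge T$, the last coefficient is at most $N^{-5}$. The function $\rho$ is $1$-Lipschitz, and $\sK$ varies by a bounded factor on each ball. We may therefore sum over a covering of the unstable positions with bounded overlap, and then over $i$. This shows that $\sum_{i\text{ unstable}}\sK_i\delta_{x_i}$ has expected mass at most $C\cE(f)+N^{-3}$.

\step{Step 3: close particles.} Fix a dyadic side length. For $Q$ of this side, let $F_j$ be the indicator of $\{\cN(Q)\ge k^{-3}n(Q)+2jk\}$, and put $\Sigma_j=\sum_Q\int f^2\cN(Q)F_j\D\PP$. Fix $i$, $\eta$, and a cube $B\subset Q$ of side $\ell_0$. Suppose that for some position in $B$, particle $i$ is close and $F_j=1$. Then $B$ is calm. Moving the particle inside $B$ changes no occupation number at scale $\ell_0$, and it changes $\cN(Q)$ by at most $k$. Hence $F_{j-1}=1$ for all positions in $B$.

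The close positions have $\nu$-measure at most $Ck^{1-pd/2}\nu(B)$. The integral of $f^2$ over them is thus at most $C\cD_B+k^{-4}\int_Bf^2\D\nu$. By Lemma~\ref{lem:calm},
\[
 \Sigma_j\le C\ell_0^2\cE(f)+k^{-4}\sum_Q\int f^2n(Q)F_{j-1}\D\PP\le C\ell_0^2\cE(f)+k^{-1}\Sigma_{j-1}.
\]
Since $\Sigma_0\le N$, we get $\Sigma_J\le C\ell_0^2(\cE(f)+N^{-4})$ for a fixed large $J$. The third measure is $k^2\ell^{-3/2}\sum_Q\cN(Q)F_J\,\delta_{y_Q}$, summed over the $O(\log N)$ side lengths. By \eqref{eq:scales}, its expected mass is at most $C\cE(f)+N^{-3}$.
\end{proof}

\section{Non-concentration of the energy}\label{sec:energy}

This section and the next are deterministic. Set
\[
 M(y,r):=m(y,r)+r^{3/2}\z(B(y,r))+k^{1/2},\qquad\bar M(y,r):=M(y,r)+k^3.
\]

\subsection{Directional energy}

Let $\sP$ be an orthogonal projection of $\R^d$ whose kernel has dimension $D-1$, and put $\phi^\sP_{ij}:=\phi_{ij}|\sP x_{ij}|^2/|x_{ij}|^2$.

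\begin{lemma}[Directional energy controls energy]\label{lem:elliptic}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item If $\mu$ is a finite measure on $\R^d$ with $\iint|u-v|^{-s}\D\mu\D\mu<\infty$, then
\[
 \sup_{r>0}r^{-s}\mu^{\otimes2}\{|u-v|\le r\}+(s-D+1)\iint\frac{\D\mu\D\mu}{|u-v|^s}\le C\iint\frac{|\sP(u-v)|^2}{|u-v|^{s+2}}\D\mu\D\mu.
\]
\item Let $\cI$ label particles lying in a ball of radius $\frac18$, and let $\mathcal G=\sum_{i\ne j\in\cI}\phi_{ij}^\sP+\sum_{i\in\cI}(1+\Lambda_i)$. For all $r>0$,
\[
 \phi(r)\,\#\{i\ne j\in\cI:|x_{ij}|\le r\}\le C\mathcal G,\qquad\sum_{i\ne j\in\cI}\phi_{ij}\le C\mathcal G\log N.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $F(r)=r^{-s}\iint e^{-|u-v|^2/r^2}\D\mu\D\mu$, which tends to zero as $r\to0$. The kernel $(D-1-2|x-\sP x|^2)e^{-|x|^2}$ is $-\frac12$ times the Laplacian of $e^{-|x|^2}$ along $\ker\sP$. It is therefore positive definite, and so
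\[
 rF'(r)+(s-D+1)F(r)\le2r^{-s-2}\iint|\sP(u-v)|^2e^{-|u-v|^2/r^2}\D\mu\D\mu.
\]
Integrate against $\mathrm dr/r$.

(b) Apply (a) to the sum of the uniform probability measures on $B(x_i,\rho_i/4)$, $i\in\cI$. For $u,v$ in the balls of $i\ne j$, we have $|u-v|\asymp|x_{ij}|$ and $|\sP(u-v)|^2\le2|\sP x_{ij}|^2+\rho_i^2+\rho_j^2$. Together with \eqref{eq:Lambda} for the self-energies, this proves the first inequality.

For the second, apply the first for each dyadic $r$ to $\cI_r=\{i\in\cI:rN^{-2/s}\le d_i\le r\}$. Each label belongs to $O(\log N)$ of these sets. If a pair with $r/2<|x_{ij}|\le r$ is not counted, then one of its labels, say $i$, has $\phi_{ij}\le CN^{-2}\phi(d_i)$. Such pairs contribute at most $C\mathcal G$.
\end{proof}

\subsection{Convex test functions}

In this subsection, $\ell_0\le b\le R/100$, $R\le\frac14$, and $y_1,\dots,y_q\in B(y,R/4)$ are $b/4$-separated points.

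\begin{lemma}[Nearby scales]\label{lem:window}
If $R/b\le L$, there are projections $\sP_1,\dots,\sP_q$ as above such that
\begin{equation}\label{eq:window}
 \sum_{l=1}^q\Big(n(y_l,3b)+\sum_{x_i\ne x_j\in B(y_l,3b)}\phi_{ij}^{\sP_l}\Big)\le C\log(R/b)\,q^{1/D}\frac bR\,M(y,R).
\end{equation}
\end{lemma}

\begin{proof}
We work in Euclidean coordinates on $B(y,R)$. Let $\mathsf E$ be a coordinate plane of dimension $D$. By Brenier's theorem \cite{Bre}, the gradient of a convex function pushes the uniform law on the unit ball of $\mathsf E$ to the empirical measure of the projections of the $y_l$. Its Legendre transform $\varphi_{\mathsf E}$ is convex and $1$-Lipschitz. The subdifferential of $\varphi_{\mathsf E}$ at each projected point has volume at least $c/q$, hence diameter at least $cq^{-1/D}$.

Extend $\varphi_{\mathsf E}$ to $\R^d$ by composing with the projection. Its spherical mean about $y_l$ is a convex function of the radius, with initial slope at least $cq^{-1/D}$. Hence the matrix $\nabla^2\varphi_{\mathsf E}(B(y_l,b))\ge0$, whose range lies in $\mathsf E$, has trace at least $cq^{-1/D}b^{d-1}$.

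Let $\varphi=\sum_{\mathsf E}\varphi_{\mathsf E}$, and let $\mathsf F$ be spanned by eigenvectors for the $D$ smallest eigenvalues of $\nabla^2\varphi(B(y_l,b))$. By the Cauchy--Binet formula, the orthogonal projection onto $\mathsf F$ is bounded below on some $\mathsf E$ by a dimensional constant. So the trace of this matrix on $\mathsf F$ is at least $cq^{-1/D}b^{d-1}$. Up to a constant, the same holds for its $D$th smallest eigenvalue. Let $\varphi_b$ be the mollification of $\varphi$ at scale $b$ by a kernel that is at least $cb^{-d}$ on $B(0,4b)$. For suitable $\sP_l$, we obtain
\[
 \nabla^2\varphi_b\ge cq^{-1/D}b^{-1}\sP_l\quad\text{on }B(y_l,3b).
\]

Take $Y=R\psi\nabla\varphi_b$, where $\psi$ is a cutoff equal to one on $B(y,R/2)$ and supported in $B(y,\frac34R)$. Then $\dv Y\ge R\psi\Delta\varphi_b-C$ and, for $u,v\in B(y,R)$,
\[
 (Y(u)-Y(v))\cdot(u-v)\ge R\psi(u)\big(\nabla\varphi_b(u)-\nabla\varphi_b(v)\big)\cdot(u-v)-C|u-v|^2.
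\]
The first term on the right is nonnegative by convexity. Pairs with a point outside $B(y,R)$, the potential $V$, and the remainder in \eqref{eq:W} contribute $O(m(y,R))$ to the virial. The balls $B(y_l,3b)$ have bounded overlap. Thus, if $G$ denotes the left side of \eqref{eq:window},
\[
 \cV(Y)\ge cq^{-1/D}(R/b)\,G-Cm(y,R).
\]
Since $L^{d+2}T^2\le k^{1/2}$, \ref{D1} gives $\cV(Y)\le C\log(R/b)M(y,R)$.
\end{proof}

\begin{proposition}[Arbitrary scales]\label{prop:allscales}
Without the assumption $R/b\le L$, one has
\begin{equation}\label{eq:allscales}
 \sum_{l=1}^qM(y_l,b)\le(\log N)^C\Big(q^{1/D}\frac bRM(y,R)+qk^{1/2}\Big).
\end{equation}
The term $qk^{1/2}$ can be dropped if $m(y_l,b)\ge k$ for all $l$.
\end{proposition}

\begin{proof}
Suppose first that $R/b\le L$. By \ref{D2} and the definition of instability, with $e$ in the range of $\sP_l$, every particle satisfies
\[
 \Lambda_i\le T+a^2\z(\{x_i\})+C\sum_{j\ne i:\,|x_{ij}|\le b}\phi_{ij}^{\sP_l}+C(a/b)^2w_i(b).
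\]
We have $(a/b)^2\le b/R$ and $a^2\le(b/R)R^{3/2}$. So Lemmas~\ref{lem:elliptic}(b) and~\ref{lem:window} give
\begin{equation}\label{eq:near}
 \sum_l\Big(n(y_l,2b)+\sum_{x_i\ne x_j\in B(y_l,2b)}\phi_{ij}\Big)\le(\log N)^Cq^{1/D}\frac bRM(y,R).
\end{equation}
This handles the pairs at distance at most $b$ in $\sum_lm(y_l,b)$. Pairs at distance in $(r/2,r]$, where $b\le r\le R/200$, carry a weight at most $2b/r$. For them we use \eqref{eq:near} at scale $2r$, with a maximal $r$-separated subset of the $y_l$, and we sum over $r=2^jb$. The remaining pairs and the terms $b^{3/2}\z(B(y_l,b))$ contribute at most $C(b/R)M(y,R)$. This proves \eqref{eq:allscales} when $R/b\le L$.

In general, we pass from $b$ to $R$ in at most $C/\varepsilon$ steps with ratios in $[100,L]$, and we argue by induction on the number of steps. Let $R'$ be the first scale above $b$. Choose a maximal $R'/4$-separated subset $\{z_j\}$ of the $y_l$. Assign each $y_l$ to a point $z_j$ within distance $R'/4$, and let $q_j$ be the number assigned to $z_j$. The first case gives
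\[
 \sum_lM(y_l,b)\le(\log N)^C\Big(\frac b{R'}\sum_jq_j^{1/D}M(z_j,R')+qk^{1/2}\Big).
\]
At most $q2^{-t}$ indices $j$ have $2^t\le q_j<2^{t+1}$. Applying the induction hypothesis to each of these $O(\log N)$ groups gives \eqref{eq:allscales}. If $m(y_l,b)\ge k$ for all $l$, the last term is absorbed by the left side.
\end{proof}

\subsection{Decay of the energy across scales}

\begin{proposition}[Energy decay]\label{prop:decay}
Fix $u,\lambda>0$. Let $\ell\le R\le\frac14$ and $\omega(y,R)\le u$, and write $n=n(y,R)$ and $\bar M=\bar M(y,R)$. For large $N$ and $\ell_0\le b\le R/100$,
\begin{align}
 \phi(b)\sum_{x_i\in B(y,R/8)}(n(x_i,b)-k)_+&\le C(b/R)^\kappa\big(\lambda n+(u/\lambda)^{1/D}\bar M\big),\label{eq:eb}\\
 \sum_{x_i\in B(y,R/5)}(w_i(\ell_0)-1)&\le k^{-1/2}\bar M.\label{eq:micro}
\end{align}
The constant $C$ does not depend on $u$ or $\lambda$.
\end{proposition}

\begin{proof}
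\emph{Step 1: a bound with logarithmic loss.} Consider the sum in \eqref{eq:eb}, taken over $B(y,R/8)$ or over $B(y,R/5)$. The particles with $n(x_i,b)\le k$ or $\phi(b)n(x_i,b)\le\lambda(b/R)^\kappa$ contribute at most $\lambda(b/R)^\kappa n$. Let $y_1,\dots,y_q$ be a maximal $b$-separated subset of the other particles. Since $n\phi(R)\le Cu$, we have $q\le C(u/\lambda)(R/b)^{s+\kappa}$. By the choice of $\kappa$,
\begin{equation}\label{eq:q}
 q^{1/D}b/R\le C(u/\lambda)^{1/D}(b/R)^{3\kappa}.
\end{equation}
These other particles contribute at most $\sum_lm(y_l,b)$, which by Proposition~\ref{prop:allscales} is at most $(\log N)^C(u/\lambda)^{1/D}(b/R)^{3\kappa}\bar M$. This proves \eqref{eq:eb} when $R/b>L$. For all $b$, it proves \eqref{eq:eb} on $B(y,R/5)$ with $C$ replaced by $(\log N)^C$.

\step{Step 2: proof of \eqref{eq:micro}.} By Step 1, \eqref{eq:omega}, and \eqref{eq:scales},
\begin{equation}\label{eq:sumomega}
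 \sum_{x_i\in B(y,R/5)}\omega(x_i,\ell_0)\le Ck\phi(\ell_0)n+C_{u,\lambda}(\log N)^C(\ell_0/R)^\tau\bar M\le k^{-3}\bar M.
\end{equation}
First consider the particles of $B(y,R/5)$ with $m(x_i,20d\ell_0)\ge k$. Apply Proposition~\ref{prop:allscales} at scale $20d\ell_0$ to a maximal separated subset of them. Its cardinality is at most $n\le CuNR^s$. So these particles contribute at most
\[
 (\log N)^C\big(uk^{ps}(\ell_0/\ell)^{D-s}\big)^{1/D}\bar M\le k^{-1}\bar M.
\]
Every other particle has $w_i(\ell_0)\le k$, and its cube $B$ of side $\ell_0$ has $n(7B)\le k$. By \eqref{eq:sumomega}, at most $Ck^{-3}\bar M$ of them have $\omega_B>1$. By \ref{D3} and $\bar M\ge k^3$, at most $Ck^{-2}\bar M$ of them are close. The rest satisfy $w_i(\ell_0)-1\le k\phi(ak^{p/2})+C\omega(x_i,\ell_0)$. Adding these bounds gives \eqref{eq:micro}.

\step{Step 3: the case $R/b\le L$.} With the points $y_l\in B(y,R/8)$ of Step 1, we must bound
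\[
 \sum_l\phi(b)\,\#\{x_i\ne x_j\in B(y_l,2b):|x_{ij}|\le b\}.
\]
By Lemmas~\ref{lem:elliptic}(b) and~\ref{lem:window}, \eqref{eq:Lambda}, and \eqref{eq:micro}, this is at most $C\log(R/b)q^{1/D}(b/R)\bar M+Ck^{-1/2}\bar M$. Now use \eqref{eq:q} and $k^{-1/2}\le k^{-1/4}b/R$.
\end{proof}

\begin{corollary}[Weak coupling and total energy]\label{cor:energy}
For each $\delta>0$ there is $u>0$ such that, for large $N$ and $\ell\le r\le\frac1{400}$,
\begin{equation}\label{eq:weak}
 \omega(y,r)\le u\quad\Longrightarrow\quad E(y,r)\le\delta\bar M(y,100r).
\end{equation}
Moreover, for all $b>0$,
\begin{equation}\label{eq:total}
 \sum_{i\ne j}\phi_{ij}\le C(N+\|\z\|),\qquad\sum_{i\ne j:\,|x_{ij}|\le b}\phi_{ij}\le C(b^\kappa+k^{-1/2})(N+\|\z\|).
\end{equation}
\end{corollary}

\begin{proof}
For \eqref{eq:weak}, use Proposition~\ref{prop:decay} with $R=100r$, with $Cu$ in place of $u$, and with $\lambda=\sqrt u$. Sum \eqref{eq:eb} over $b=2^{-j}r\ge\ell_0$ and add \eqref{eq:micro}. Subtracting $k$ in \eqref{eq:eb} costs $Ck\phi(\ell_0)n$, and the pairs at distance more than $r$ contribute $Cun$.

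For \eqref{eq:total}, cover $\T^d$ by balls of radius $\frac1{32}$, take $R=\frac14$, and note that $\omega(y,\frac14)\le C$. The same summation shows that $S=\sum_{i\ne j}\phi_{ij}$ satisfies
\[
 S\le C(1+\lambda)N+C(\lambda^{-1/D}+k^{-1/2})(S+N+\|\z\|).
\]
Taking $\lambda$ large gives the first bound. Summing only over the scales below $b$ then gives the second.
\end{proof}

\section{Rough cubes}\label{sec:rough}

Let $C_\infty$ be an upper bound for $\exp(2\|V\|_\infty+\beta\int\g)$ over the allowed $\beta$ and $V$. A probability density bounded by $C_\infty$, used in place of the empirical measure, has $\omega_B\le CC_\infty b^\tau$. Fix $A>1+CC_\infty$. A dyadic cube of side $b\in[\ell,1]$ is \emph{rough} if $\omega_B>Ab^\gamma$. We show that the defect pays for all rough cubes.

Let $\psi$ be smooth and radial with $\mathbf 1_{B(0,1)}\le\psi\le\mathbf 1_{B(0,2)}$. Let $R=Kr\le\frac14$ with $K\ge8$. The radial field $Y$ with divergence $\psi((\cdot-y)/r)-(4/K)^d\psi(4(\cdot-y)/R)$ is supported in $B(y,R/2)$. Writing out its virial gives
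\begin{equation}\label{eq:ideal}
 n(y,r)\le(4/K)^dn(y,R)+C_K\big(E(y,R)+R\,n(y,R)\big)+|\cV(Y)|.
\end{equation}

\subsection{Macroscopic cubes}

\begin{proposition}[Macroscopic rough cubes]\label{prop:macro}
For each $b_0>0$ there is $c_{b_0}>0$ such that, for large $N$, every configuration with a rough cube of side at least $b_0$ has $\|\z\|\ge c_{b_0}N$.
\end{proposition}

\begin{proof}
Otherwise there are such configurations with $N\to\infty$ and $\|\z\|=o(N)$. Along a subsequence, $\beta$ converges, $V$ converges in $C^1$, and the empirical measures converge weakly to some $\mu$. We show that $\mu\le C_\infty\D x$, which contradicts the choice of $A$.

By \eqref{eq:total}, $\mu$ has finite energy, and $N^{-1}\sum_{i\ne j}\phi_{ij}\delta_{(x_i,x_j)}$ converges weakly to $\beta|u-v|^{-s}\mu^{\otimes2}$. By \ref{D1}, $\cV(Y)=o(N)$ for each smooth $Y$. Hence
\begin{equation}\label{eq:stationary}
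 \int(\dv Y-Y\cdot\nabla V)\D\mu=\frac\beta2\iint(Y(u)-Y(v))\cdot\nabla\g(u-v)\D\mu\D\mu.
\end{equation}
Let $E_\mu,m_\mu,\omega_\mu$ be the analogues for $\mu$ of $E/N$, $m/N$, and $\omega$. Then \eqref{eq:ideal} holds for $\mu$ without the virial term. Also, \eqref{eq:weak} passes to the limit: for small $r$,
\begin{equation}\label{eq:weakmu}
 \omega_\mu(y,r)\le u(\delta)\quad\Longrightarrow\quad E_\mu(y,r)\le\delta\,m_\mu(y,200r).
\end{equation}
Put $h=\g*\mu$, and let $\Sigma$ be the set of $y$ for which $\omega_\mu(y,r)$ does not tend to zero as $r\to0$.

\step{Step 1: regularity outside $\Sigma$.} Fix $\alpha'$ with $\max(s+\tau,d-\tau)<\alpha'<d$. By \eqref{eq:ideal} and \eqref{eq:weakmu}, there is a large $K$ such that
\begin{equation}\label{eq:contract}
 m_\mu(z,r/K)\le K^{-\alpha'}m_\mu(z,r)\quad\text{whenever $r$ and $\omega_\mu(z,r)$ are small enough.}
\end{equation}
Let $y\notin\Sigma$. Iterating \eqref{eq:weakmu} with $\delta=\frac12200^{-s}$ shows that $r^{-s}m_\mu(y,r)\to0$. Hence, for a small $r$, the quantity $\omega_\mu(z,r)+r^{-s}m_\mu(z,r)$ is as small as we wish for all $z\in B(y,r)$. We may then iterate \eqref{eq:contract} indefinitely, because by \eqref{eq:omega} the decay already obtained keeps $\omega_\mu$ small. Thus $\mu(B(z,t))\le C_yt^{\alpha'}$ for $z$ near $y$ and all $t$. In particular, $\Sigma$ is closed.

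For $z$ near $y$, it follows that $E_\mu(z,t)\le C_yt^{\alpha'+\tau}$. With $\theta=\alpha'+\tau-d>0$, \eqref{eq:stationary} gives
\begin{equation}\label{eq:campanato}
 \Big|\int\dv Y\D\mu\Big|\le C_yt^{d+\theta}\qquad\text{for }Y\in C_c^\infty(B(z,t)),\ |\nabla Y|\le1.
\end{equation}
The mollifications $\mu_t$ of $\mu$ therefore satisfy $|\nabla\mu_t|+|\partial_t\mu_t|\le C_yt^{\theta-1}$. So $\mu$ has a $C^\theta$ density near $y$.

If $\theta+\sigma<1$, write $\mu=\mu(z)\D x+\mu'$ in \eqref{eq:stationary}. The right side vanishes for a constant density. The terms containing $\mu'$ are at most $C_yt^{d+\theta+\sigma}$, because their kernel is bounded by $C|u-v|^{-s}\min(1,t/|u-v|)$. Hence \eqref{eq:campanato} holds with $\theta+\sigma$ in place of $\theta$. After finitely many steps, lowering $\theta$ slightly if equality occurs, we reach $\theta+\sigma>1$. Then $h$ is $C^1$ near $y$, and \eqref{eq:stationary} reads $\nabla\mu=-\mu\nabla(V+\beta h)$. We conclude that
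\begin{equation}\label{eq:gibbs}
 \mu=c_\Omega e^{-V-\beta h}\D x\quad\text{on each component $\Omega$ of $\T^d\setminus\Sigma$.}
\end{equation}

\step{Step 2: the size of $\Sigma$.} By dominated convergence, $h=\infty$ on $\Sigma$, so $\mu(\Sigma)=0$. By \eqref{eq:omega}, $\limsup_{r\to0}r^{-s}\mu(B(y,r))>0$ for $y\in\Sigma$. The density theorem \cite[Thm.~6.9]{Mat} gives $\mathcal H^s(\Sigma)=0$. If $s\le d-1$, it follows that $\T^d\setminus\Sigma$ is connected.

\step{Step 3: if $s>d-1$, then $\Sigma$ is empty.} Otherwise there is an open ball $\mathcal O\subset\T^d\setminus\Sigma$, of radius $\varrho<\frac1{10}$, whose boundary meets $\Sigma$. By \eqref{eq:gibbs}, $\mu$ has bounded density in $\mathcal O$. For $z\in\partial\mathcal O$ with outer normal $e$, write $x-z=x_1e+x'$ with $x'\perp e$. Fix a large $K$ and define
\[
 \Pi(z,t):=\{|x_1|\le t,\ |x'|\le Kt\},\qquad S(t):=\sup_{z\in\partial\mathcal O}\iint_{\Pi(z,t)^2}|u-v|^{-s}\D\mu\D\mu.
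\]
Below, $t\le t_0$, where $t_0$ and the constants $C'$ may depend on $K$, $\mathcal O$, and $\mu$. Write $\Pi^*=\Pi(z,4t)$. By Cauchy--Schwarz, $\mu(\Pi^*)\le\mathsf n:=C(K^{d-1}t^sS(4t))^{1/2}$.

We test \eqref{eq:stationary} with $Y=-t\,\chi(x_1/t)\psi(x'/(Kt))\,e$. Here $\chi\ge0$ is supported in $[-2,2]$, is nonincreasing on $[-1,\infty)$, and has $\chi'=-1$ on $[-1,1]$. The points of $\Pi^*$ with $x_1<-t$ lie in $\mathcal O$, so $\int\dv Y\D\mu\ge-C't^d$. The potential $V$, the smooth part of $\g$, and the pairs at distance at least $\frac14$ contribute $O(t\mathsf n)$. It remains to bound from below the integral of $(Y(u)-Y(v))\cdot(u-v)|u-v|^{-s-2}$. By symmetry we may assume that $u$ lies in the support of $Y$. There are four types of pairs.
\begin{enumerate}[label=(\alph*)]
\item Both points lie in $\Pi^*\cap\{x_1\ge-t\}$. Then
\[
 (Y(u)-Y(v))\cdot(u-v)\ge\mathbf 1_{\Pi(z,t)^2}(u_1-v_1)^2-CK^{-1}|u-v|^2.
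\]
\item One point lies in $\mathcal O$ and the other in $\Pi^*$. These pairs contribute at most $C'\mathsf nt^\sigma$ in absolute value, since $\sigma<1$.
\item The point $v$ is outside $\Pi^*\cup\mathcal O$, and $|v-z|\le\sqrt{\varrho t}$. If $v_1\ge2t$, the integrand is nonnegative. Otherwise $|v_1|\le2t$, $|v'|>4Kt$, and $v$ is within $3t$ of $\partial\mathcal O$. Such points at distance about $R$ from $z$ are covered by $C(R/(Kt))^{d-1}$ boxes $\Pi(z',4t)$. Summing over dyadic $R\ge Kt$, they contribute at most
\[
 C\mathsf n^2\sum_Rt^2R^{-s-2}(R/(Kt))^{d-1}\le CK^{-1}S(4t).
\]
\item The point $v$ has $|v-z|>\sqrt{\varrho t}$. These pairs contribute at most $C\mathsf n\,tF(t)$, where $F(t):=\sup_{z\in\partial\mathcal O}\int_{|v-z|>\sqrt{\varrho t}}|v-z|^{-s-1}\D\mu(v)$.
\end{enumerate}
We apply Lemma~\ref{lem:elliptic}(a) to the main term in (a), with $D=d$ and $s-D+1>0$. This gives
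\[
 S(t)\le CK^{-1}S(4t)+C't^d+C'(t^sS(4t))^{1/2}\big(t^\sigma+tF(t)\big).
\]

Let $\Theta(t)=1+\sup_{t\le r\le4t_0}(r^{-d}S(r))^{1/2}$, which is finite. For $r\ge t$ and $z\in\partial\mathcal O$ we have $\mu(B(z,r))\le C'\Theta(t)r^{s+\sigma/2}$. Hence $tF(t)\le C'\Theta(t)t^{1/2+\sigma/4}$, and
\[
 t^{-d}S(t)\le C'+\big(CK^{-1}+C't^{\sigma/2}+C't^{1/2-\sigma/4}\big)\Theta(t)^2.
\]
For $K$ large and $t$ small, the bracket is at most $\frac14$. So $\Theta$ is bounded. Then $\mu(B(z,r))\le C'r^{s+\sigma/2}$ for all $z\in\partial\mathcal O$, and $\partial\mathcal O$ does not meet $\Sigma$. This is a contradiction.

In all cases, $\T^d\setminus\Sigma$ is connected, and $\Sigma$ is null both for $\mu$ and for Lebesgue measure. Thus $\mu\propto e^{-V-\beta h}\D x$. Since $h\ge0$, Jensen's inequality gives $\mu\le C_\infty\D x$.
\end{proof}

\subsection{All scales}

Suppose that $B$ is rough and that its parent $\hat B$ is not. Then $\omega_B\le C\omega_{\hat B}\le Cb^\gamma$. The cubes at distance at least $jb$ from $B$ contribute to $\omega_B$ at most
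\[
 2^{-\tau}(1+1/j)^{s+\tau}\omega_{\hat B}\le2^{\gamma-\tau}(1+1/j)^{s+\tau}Ab^\gamma.
\]
Since $\gamma<\tau$, this is at most $(1-c)Ab^\gamma$ for a fixed large $j$. Hence there are constants $C_1,c_1,K_0$ such that
\begin{equation}\label{eq:critical}
 Ab^\gamma<\omega_B\le C_1b^\gamma,\qquad n(y_B,K_0b)\ge c_1Nb^\alpha.
\end{equation}
A cube of side $b\ge\ell$ satisfying \eqref{eq:critical} is called \emph{critical}. One particle adds at most $\phi(b)\le b^\gamma$ to $\omega_B$. We enlarge $C_1$ accordingly. Then $B$ is critical for $X$ whenever $B$ is rough and $\hat B$ is not, either for $X$ or for one of its environments.

For a cube of side $\ell$, put $E_B:=\sum_{x_i\in B}\sum_{x_j\in3B,\,j\ne i}W(x_{ij})$.

\begin{proposition}[Cost of rough cubes]\label{prop:cost}
For every configuration,
\[
 \sum_{B\text{ critical}}Nb^{\alpha-1}+\sum_{B\text{ rough}}n(B)\Big(\omega_B+\log\frac2b\Big)+\sum_{\substack{B\text{ of side }\ell\\ B\text{ rough or }E_B>k^5}}E_B\le C\|\z\|.
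\]
\end{proposition}

\begin{proof}
We choose constants in the following order: $K\ge100dK_0$ large, $\delta$ small, and $b_0$ small.

\step{Step 1: the energy near a cube.} Let $\ell\le b\le b_0$ and $\omega_B\le C_1b^\gamma$. Put $y=y_B$ and $r_j=100^jKb$, and let $J$ be the last index with $r_J\le b^{3/4}$. For $j\le J$, \eqref{eq:omega} gives
\[
 \omega(y,r_j)\le Cb^{\gamma/2},\qquad n(y,r_j)\le CNb^\alpha(r_j/b)^{s+\tau}.
\]
We may thus apply \eqref{eq:weak} at $r_0,\dots,r_{J-1}$ and \eqref{eq:total} at $r_J$. For $\delta$ and $b_0$ small, $\delta^J\le b^{d+2}$. Since $k^3=o(Nb^\alpha)$, we obtain
\begin{equation}\label{eq:ZB}
 E(y,Kb)\le C_K\delta Nb^\alpha+CZ_B,\qquad Z_B:=\sum_{j=0}^J\delta^jr_j^{3/2}\z(B(y,r_j))+b^{d+2}\|\z\|.
\end{equation}
The sum of $Z_B$ over all cubes of side $b$ is at most $C_Kb^{3/2}\|\z\|$.

\step{Step 2: critical cubes.} Let $B$ be critical with $b\le b_0$. Apply \eqref{eq:ideal} with $r=K_0b$ and $R=Kb$. By \ref{D1}, the virial is at most $\delta m(y,Kb)+C_{K,\delta}(T^2+Z_B)$. Hence
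\[
 c_1Nb^\alpha\le\big(CK^{s+\tau-d}+C_K(\delta+b_0)\big)Nb^\alpha+C_{K,\delta}(T^2+Z_B).
\]
We now fix $K,\delta,b_0$ so that the bracket is at most $c_1/2$. Since $T^2=o(Nb^\alpha)$,
\begin{equation}\label{eq:paid}
 Nb^\alpha+\bar M(y_B,Kb)\le CZ_B.
\end{equation}
As $\sum_bb^{1/2}<\infty$ over dyadic $b\le1$, this bounds the first sum for $b\le b_0$. Larger critical cubes contribute at most $CN$. If there is one, then $N\le C\|\z\|$ by Proposition~\ref{prop:macro}.

\step{Step 3: the other sums.} Suppose first that all rough cubes have side at most $b_0$. Each of them lies in a maximal rough cube $Q$, which is critical. Let $R$ be the side of $Q$, and let $\bar M=\bar M(y_Q,KR)$. If $B$ is rough and $x_i\in B$, then $k\phi(b)\le Ck^{-3}\omega_B$. So \eqref{eq:omega} gives
\[
 \omega_B\le C\sum_{r=b,2b,4b,\dots}(b/r)^\tau\phi(r)(n(x_i,r)-k)_+.
\]
For $r\le R$, we use \eqref{eq:eb} on $B(y_Q,KR)$ with $u=\lambda=1$. The terms with $r>R$ add up to at most $C(b/R)^\tau\omega_Q$. Therefore
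\begin{equation}\label{eq:roughsum}
 \sum_{B\subset Q\text{ rough of side }b}n(B)\,\omega_B\le C(b/R)^\tau\bar M.
\end{equation}
For rough cubes, $1\le b^{-\gamma}\omega_B$. Since $\tau=2\gamma$, the part of the second sum inside $Q$ is at most $C\bar M/R$. Also, $\sum_{B\subset Q}E_B\le C\bar M$. By \eqref{eq:paid}, these bounds sum over $Q$ to at most $C\|\z\|$. If a cube $B$ of side $\ell$ is not rough and $E_B>k^5$, then \eqref{eq:ZB} gives $E_B\le Ck^4+CZ_B$. So $E_B\le CZ_B$, and these terms also sum to at most $C\|\z\|$.

Finally, suppose that some rough cube has side larger than $b_0$. Use \eqref{eq:eb} on balls of radius $\frac14$, together with \eqref{eq:total}. This gives \eqref{eq:roughsum} with $Q=\T^d$, $R=1$, and $\bar M=C(N+\|\z\|)$. The last two sums are then at most $C(N+\|\z\|)$, and Proposition~\ref{prop:macro} concludes the proof.
\end{proof}

\section{Conditional entropies}\label{sec:onesite}

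\begin{proof}[Proof of \eqref{eq:onesite}]
We may assume $f\ge0$. In Steps 1 and 2 we fix $i$ and $\eta$, and we compute $\omega_B$ and roughness in $\eta$. Write $\D\nu=e^{-U}\D x$. Let $f_B$ be the $\nu$-mean of $f$ on $B$, and let $U_B\ge0$ be the potential of the particles of $\eta$ in $3B$. On $B$, the function $U-U_B$ oscillates by at most $C(1+\omega_B)$, and $U_B$ has Lebesgue mean at most $C\omega_B$.

\step{Step 1: dyadic decomposition.} We claim that
\begin{equation}\label{eq:dyadic}
 \Ent_\nu(f^2)\le C\int|\nabla f|^2\D\nu+C\sum_{B:\,b\ge\ell}\inf_{c\ge0}\int_B(f-c)^2\vartheta_B\D\nu,
\end{equation}
where $\vartheta_B=1+\omega_B$ if $b>\ell$, and $\vartheta_B=\log N+\omega_B+U_B$ if $b=\ell$.

By the chain rule, $\Ent_\nu(f^2)$ is the sum of the terms $\Ent_{\nu|_B}(v^2)$ for $b>\ell$ and the terms $\Ent_{\nu|_B}(f^2)$ for $b=\ell$. Here $v\ge0$, and $v^2$ is the conditional mean of $f^2$ on the children of $B$. By Jensen's inequality, each child has measure at least $e^{-C(1+\omega_B)}\nu(B)$. So \eqref{eq:rothaus} gives
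\[
 \Ent_{\nu|_B}(v^2)\le C(1+\omega_B)\int_B(v-c)^2\D\nu\le C(1+\omega_B)\int_B(f-c)^2\D\nu.
\]
For $b=\ell$, partition $B$, up to a null set, into the maximal dyadic subcubes $B'$ on which $U$ oscillates by at most one. On each of them, $\nu$ satisfies a logarithmic Sobolev inequality with a dimensional constant. With $B'(x)$ denoting the cube that contains $x$, we get
\[
 \Ent_{\nu|_B}(u^2)\le C\int_B|\nabla u|^2\D\nu+\int_Bu^2(x)\log\frac{\nu(B)}{\nu(B'(x))}\D\nu(x).
\]
The side of $B'(x)$ is at least $c\min(\ell,\dist(x,\eta)^{s+1})$, so the logarithm is at most $C\vartheta_B(x)$. Taking $u=f-c$ and using \eqref{eq:rothaus} proves \eqref{eq:dyadic}.

\step{Step 2: a Poincar\'e inequality with obstacles.} Let $Q$ be a cube of side $R>\ell$ that is not rough. Let $\mathcal T(Q)$ be the family of its maximal rough subcubes. Let $\mathcal S(Q)$ be the family of cubes of side $\ell$ that tile the rest of $Q$. We claim that
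\begin{equation}\label{eq:obstacles}
 \inf_{c\ge0}\int_Q(f-c)^2\D\nu\le C\frac{R^2}{\ell^2}\sum_{B\in\mathcal S(Q)}\cD_B+C\sum_{B\in\mathcal T(Q)}\frac Rb\Big(\int_{3B}f^2\D\nu+\frac{b^d}{R^d}\int_Qf^2\D\nu\Big).
\end{equation}

If $B\in\mathcal S(Q)$, no cube between $B$ and $Q$ is rough. The mean of $U_Q$ on $B$ is then at most $C\sum_{B\subset B'\subset Q}\omega_{B'}\le C$. After multiplying $\nu$ by a constant, we may therefore assume that $\D\nu\le C\D x$ on $Q$ and that $\nu(B)\asymp\ell^d$ for $B\in\mathcal S(Q)$.

Let $F=f_B$ on each $B\in\mathcal S(Q)$, and $F=0$ elsewhere. Let $c\ge0$ be a Lebesgue median of $F$ on $Q$, so that $c^2\le CR^{-d}\int_Qf^2\D\nu$. Let $\Phi_\pm=(F-c)_\pm^2$ on the cubes of $\mathcal S(Q)$, and $\Phi_\pm=0$ elsewhere. Define the cutoff $\psi=\min(1,\min_{B\in\mathcal T(Q)}\dist(\cdot,B)/b)$, which equals one outside the cubes $3B$. Each function $\psi\Phi_\pm$ vanishes on at least half of $Q$. With $\Phi=\Phi_++\Phi_-$, the Poincar\'e inequality for functions of bounded variation gives
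\[
 \int_Q\Phi\le CR\sum_{B\sim B'}\ell^{d-1}|f_B-f_{B'}|\big(|f_B-c|+|f_{B'}-c|\big)+C\sum_{B\in\mathcal T(Q)}\frac Rb\int_{3B\cap Q}\Phi.
\]
The first sum is over adjacent cubes of $\mathcal S(Q)$, for which $\ell^d|f_B-f_{B'}|^2\le C\cD_B$. By Young's inequality, the first term is at most $\frac12\int_Q\Phi+C(R/\ell)^2\sum_{\mathcal S(Q)}\cD_B$. In the second sum, $\int_{3B\cap Q}\Phi\le C\int_{3B}f^2\D\nu+Cc^2b^d$. Finally,
\[
 \int_Q(f-c)^2\D\nu\le C\int_Q\Phi+2\sum_{B\in\mathcal S(Q)}\cD_B+C\sum_{B\in\mathcal T(Q)}\Big(\int_Bf^2\D\nu+c^2b^d\Big).
\]
This proves \eqref{eq:obstacles}.

\step{Step 3: summation.} We apply $\langle\cdot\rangle$ to \eqref{eq:dyadic}. The gradient term gives $C\cE(f)$. A cube of side $\ell$ that is not rough is calm, so Lemma~\ref{lem:calm} applies to it. There are three kinds of cubes.

For a rough cube, take $c=0$. A cube that is rough for $\eta$ is rough for $X$. By Proposition~\ref{prop:cost}, these cubes contribute at most $C\int\|\z\|f^2\D\PP$.

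For a cube of side $\ell$ that is not rough, take $c=f_B$. Since $\int_BU_B\mathbf 1_{U_B>k^5}\D\nu\le e^{-k}\nu(B)$,
\[
 \int_B(f-f_B)^2\vartheta_B\D\nu\le Ck^5\cD_B+2\int_Bf^2\big(U_B\mathbf 1_{U_B>k^5}+e^{-k}\big)\D\nu.
\]
By Lemma~\ref{lem:calm}, \eqref{eq:scales}, and Proposition~\ref{prop:cost}, these cubes contribute at most $C\cE(f)+C\int(\|\z\|+Ne^{-k})f^2\D\PP$.

For a larger cube $Q$ that is not rough, we have $\vartheta_Q\le C$, and we use \eqref{eq:obstacles}. The sides of the ancestors of any cube sum to at most two. So the first term of \eqref{eq:obstacles} contributes $C\cE(f)$ by Lemma~\ref{lem:calm}. In the second term, each $B\in\mathcal T(Q)$ is critical for $X$. Moreover, $n(3B)\le CNb^\alpha$ and $n(Q)\le CNR^\alpha$ in $X$. Since $\alpha<d$, this term contributes at most
\[
 C\int f^2\sum_{B\text{ critical}}\ \sum_{Q\supset B}\frac Rb\Big(Nb^\alpha+\frac{b^d}{R^d}NR^\alpha\Big)\D\PP
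 \le C\int f^2\sum_{B\text{ critical}}Nb^{\alpha-1}\D\PP\le C\int\|\z\|f^2\D\PP.
\]
Adding the three contributions and using \eqref{eq:defect} gives \eqref{eq:onesite}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For large $N$, Theorem~\ref{thm:cond} gives
\begin{equation}\label{eq:defective}
 \Ent_\PP(f^2)\le C\cE(f)+\tfrac12\int f^2\D\PP.
\end{equation}
If $\PP(f\ne0)\le\frac12$, then $\Ent_\PP(f^2)\ge(\log2)\int f^2\D\PP$ by Jensen's inequality. Since $\log2>\frac12$, it follows that $\int f^2\D\PP\le C\cE(f)$ for such $f$. For general $f$, we apply this to the positive and negative parts of $f$ minus a median, and we obtain $\Var_\PP(f)\le C\cE(f)$. Now \eqref{eq:lsi} follows from \eqref{eq:rothaus} and from \eqref{eq:defective} for $f-\int f\D\PP$. Lemma~\ref{lem:fixed} covers the finitely many remaining values of $N$.
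\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:chaos}]
Part (i) holds because the $W^{2,\infty}$ norm of $\beta^{-1}\log\mu+\g*\mu$ is bounded in terms of that of $\log\mu$.

For (ii), the logarithmic Sobolev inequality gives $\sH(f_N^t\mid\PP)\le e^{-2\rho_*t/\beta}\sH(f_N^0\mid\PP)$; see \cite[Thm.~5.2.1]{BGL}. It suffices to recall why the density of $\PP$ is at most $e^{CN^{s/d}}$. Write $\g_0:=\g-\int\g=c\int_0^\infty t^{\sigma/2-1}(\mathsf p_t-1)\D t$, where $\mathsf p_t$ is the heat kernel. The part $t<N^{-2/d}$ is at least $-CN^{-\sigma/d}$. The rest is positive definite and is at most $CN^{s/d}$ at the origin. Hence $N^{-1}\sum_{i\ne j}\g_0(x_{ij})\ge-CN^{s/d}$. The partition function for $\g_0$ is at least one by Jensen's inequality.
\end{proof}

\section{Perspective and outlook}\label{sec:outlook}

\subsection{Dependence on the temperature}

The constant is ineffective because Proposition~\ref{prop:macro} is proved by compactness. We obtain no rate for $\rho_*$ as $\beta\to\infty$.

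\subsection{The whole space}

Sections~\ref{sec:defect} and~\ref{sec:energy} are local, and they use the external potential only through bounds on its first two derivatives. With quadratic confinement on $\R^d$, the external force is unbounded and can balance dense structures far from the origin. A whole-space version of Theorem~\ref{thm:main} for $s>d-2$ would need a form of Proposition~\ref{prop:cost} that is uniform at infinity. We have not proved such an estimate.

\end{document}
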